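\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Orb}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\Bx}{\mathcal B}
\newcommand{\he}{\hat e}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Wannier's threshold law]{Wannier's threshold law for the classical two-electron atom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1953 Wannier predicted that the cross section for ionizing a one-electron atom by electron impact vanishes at threshold like $E^\la$, with $\la=1.127\ldots$ for hydrogen. His derivation is classical. It rests on a linearization and on a statistical hypothesis about the motion near the nucleus. We prove the law for the full classical problem in space, for every nuclear charge $Z\ge1$, with no such hypothesis. We also prove that the sharing of energy between the electrons has a limiting distribution, independent of how the collision began. For $Z<9/4$ we show that the electrons miss being back to back by an angle of exact order $E^{1/4}$. Following \cite{MMS}, we treat parabolic motions as the stable manifold of restpoints at infinity. Wannier's exponent is an eigenvalue at these restpoints, and $Z<9/4$ is the range in which they also have nonreal eigenvalues.
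\end{abstract}
\maketitle

\section{Introduction and Results.}

Two electrons $q_1,q_2\in\R^3$ moving around a fixed nucleus of charge $Z\ge1$ have energy
\begin{equation}\label{ham}
E=\tfrac12\big(|p_1|^2+|p_2|^2\big)-U,\qquad U=\frac Z{r_1}+\frac Z{r_2}-\frac1{r_{12}},
\end{equation}
where $r_i=|q_i|$ and $r_{12}=|q_1-q_2|$. At energy zero they can leave the nucleus back to back, along the parabolic homothetic solution
\begin{equation}\label{wan}
q_1=-q_2=\alpha\,t^{2/3}\,n,\qquad |n|=1,\quad \alpha^3=\tfrac92\big(Z-\tfrac14\big).
\end{equation}

Suppose that one electron is bound, with binding energy $1$, and that the other is fired at it from infinity. The collision is \emph{ionizing} if $r_1$ and $r_2$ both tend to infinity afterwards. This is impossible for $E<0$. Let $\sigma(E)$ be the cross section for ionization, with the target taken from the microcanonical ensemble (definition \ref{def:sigma}). Wannier \cite{Wannier} argued that for small $E>0$ the ionizing solutions follow \eqref{wan}, and he deduced that $\sigma(E)$ is proportional to $E^\la$, where
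\begin{equation}\label{lambda}
\la=\frac14\left(\sqrt{\frac{100Z-9}{4Z-1}}-1\right).
\end{equation}
For $Z\ge1$ we have $1<\la<1.13$. The law was later rederived semiclassically \cite{Peterkop,Rau} and observed in experiment \cite{CR}.

Wannier examined only the outgoing part of the motion. He assumed that solutions emerge from a ``reaction zone'' around the nucleus with a distribution that neither favors nor avoids double escape. But that distribution is determined by Newton's equations, and the reaction zone contains triple collision, where the flow is singular. This leaves three questions. Is the law a consequence of the equations, with a finite, nonzero coefficient? Do the escaping electrons forget how the collision began? How nearly opposite are their final directions? We answer the first two for all $Z\ge 1$.

\begin{theorem}\label{main}
For every $Z\ge1$ there is a constant $0<c<\infty$ such that
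\[\sigma(E)=\big(c+o(1)\big)E^\la\qquad\text{as }E\to0^+.\]
\end{theorem}

The cross section is a normalized value of a measure $\nu_E$ on incoming orbits, and the ionizing orbits with $E\le1$ all lie in a compact space $\X$ (subsection \ref{sec:flux}). For an ionizing orbit $\gamma$ with final velocities $u_1,u_2$, let $\xi=|u_1|^2/2E$ be the first electron's share of the energy and let $\theta$ be the angle between $u_1$ and $u_2$. Where these are undefined, give them any fixed values.

\begin{theorem}\label{sharing}
There are a finite nonzero measure $\nu_*$ on $\X$ and an atomless probability measure $\rho$ on $[0,1]$ such that, for every continuous $F$ on $\X\times[0,1]\times[0,\pi]$,
\[\lim_{E\to0^+}E^{-\la}\int_{\rm ionizing}F(\gamma,\xi,\theta)\,d\nu_E=\iint F(\gamma,\xi,\pi)\,d\nu_*(\gamma)\,d\rho(\xi).\]
The measure $\nu_*$ is carried by zero energy orbits asymptotic to \eqref{wan}, and $\rho$ is determined by the collinear problem.
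\end{theorem}

The third question has the following answer in a range which contains H and He$^+$.

\begin{theorem}\label{angle}
Let $1\le Z<9/4$. For every $\delta>0$ there is $C$ such that, for all small $E>0$, the inequalities
\[C^{-1}E^{1/4}\le\pi-\theta\le CE^{1/4}\]
hold for all but a fraction $\delta$ of the ionizing orbits, as measured by $\nu_E$.
\end{theorem}

These are theorems of classical mechanics. They do not prove the quantum threshold law, and we do not compute $c$.

\subsection{McGehee blow-up and the Wannier exponent}
Moeckel, Montgomery and S\'anchez Morgado \cite{MMS} studied action minimizers of the gravitational three-body problem by means of McGehee's blow-up \cite{McGehee}, applied at infinity. Parabolic solutions become the stable manifolds of restpoints. Global questions about them are then decided by the eigenvalues at these restpoints, together with the way the symplectic form scales there. We use the same idea to measure the set of solutions which stay near a parabolic one for a long time.

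The restpoints corresponding to \eqref{wan} form a two-sphere $N$. Their nontrivial eigenvalues have exactly the form found in \cite{MMS} at the Euler configurations:
\begin{equation}\label{eigs}
\tfrac14\big(-1\pm\sqrt{25+16\nu}\big),\qquad \tfrac14\big(-1\pm\sqrt{1-8\nu}\big),\qquad\text{here with }\nu=\frac1{4Z-1}.
\end{equation}
The positive one is $\la$. The spiraling condition $\nu>1/8$ of \cite{MMS} becomes $Z<9/4$.

At energy zero the stable manifold of $N$ is a hypersurface. We will see that at energy $E$ the ionizing orbits fill a layer near it, of thickness proportional to $E^\la$. Scaling carries the hypersurface to itself and changes the binding energy of the target. So the hypersurface meets the incoming ensemble transversally, and this fact replaces Wannier's hypothesis. The intersection is not compact, because of near triple collisions, and these require a separate estimate.

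{\bf Remark.} The exponent \eqref{lambda} and the picture of a thin layer are Wannier's. The limiting energy distribution and the width $E^{1/4}$ also belong to the physical theory \cite{VG,Rau}. The microcanonical ensemble is that of Abrines and Percival \cite{AP}. The blown-up two-electron flow was described, partly numerically, by Choi, Lee and Tanner \cite{CLT,LTC}, and Heggie and Sweatman \cite{HS} derived analogous power laws for stellar encounters. For rigorous scattering results at fixed positive energy in the gravitational problem see \cite{DMMY,Moeckel26}. We know of no earlier proof of the threshold law from the equations of motion. Among our tools, the boundary value problem in lemma \ref{key}(A) is Shilnikov's \cite{Shilnikov}, its Jacobian is estimated as in the volume lemma of \cite{BR}, and the comparison in lemma \ref{key}(C) is of the kind used in \cite{Moeckel81}.

\section{The key lemmas}

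Let $r=|(q_1,q_2)|$. The lemmas refer to a box $\Bx$ around $N$ in the space $\M$ of states modulo scaling. The box is constructed in subsection \ref{sec:box}. It has coordinates $(y,w,\e)$ with
\[y\in D,\qquad |w|\le\delta_2,\qquad 0\le\e\le\delta_3 .\]
Here $\e=Er$, the set $D=\{w=\e=0\}$ is a local stable manifold of $N$, and $w$ is the coordinate with eigenvalue $\la$. Orbits come in through the \emph{entry face} $y\in\partial D$. The orbit of $y\in D$ tends to a restpoint $n(y)\in N$, whose unstable manifold $W^u(n(y))$ is a graph over $(w,\e)$.

If the solution through a point $P$ of the entry face began with a target of binding energy $e$, put $\he(P)=re$. Otherwise put $\he(P)=0$. Fix $\eta>0$ with $2\eta<\la-1$ and $2(\la+\eta)<3$. The letter $C$ denotes constants which may change from line to line.

\subsection{For theorem \ref{main}}
The first lemma gives the thickness of the layer, controls the dependence of the past on the entry point, and shows that the coefficient will not vanish.

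\begin{lemma}\label{key}
\begin{enumerate}[(A)]
\item Let $y_0\in\partial D$, $|x|\le\delta_2$ and $0<\e_0\le\delta_3$. There is exactly one $w_0=W(y_0,x,\e_0)$ such that the orbit of $(y_0,w_0,\e_0)$ stays in $\Bx$ until $\e=\delta_3$, and has $w=x$ at that moment. It satisfies
\[|W|+\e_0|\partial_{\e_0}W|\le C\e_0,\qquad 0<\partial_xW\le C\e_0^{\la}.\]
As $\e_0\to0$, the exit point tends to the point of $W^u(n(y_0))$ with coordinates $(x,\delta_3)$, and $\e_0^{-\la}\partial_xW\to A(y_0)B(x)$ for certain positive continuous functions $A$ and $B$.
\item Near $\partial D$ in the entry face, $\he$ is bounded, and there is $c_0>0$ such that
\[|d\log\he|\le C\he^{-\la-\eta}\qquad\text{wherever }\he>0\text{ and }\e_0\le c_0\he .\]
If a sequence of such points converges to $P$, and $\he$ is bounded away from zero along it, then $\he(P)>0$.
\item The function $\he$ does not vanish identically on $\partial D$.
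\end{enumerate}
\end{lemma}

\subsection{For theorem \ref{sharing}}
What happens after the exit is decided on $W^u(n)$. By rotational symmetry it does not depend on $n$.

\begin{lemma}\label{eject}
Consider the solution through the point of $W^u(n)$ with coordinates $(x,\delta_3)$. Except for at most two values of $x$, one of the following holds.
\begin{enumerate}[(i)]
\item The electrons escape with nonzero, oppositely directed velocities. All nearby solutions are ionizing, and their final velocities vary continuously.
\item Neither this solution nor any nearby one is ionizing.
\end{enumerate}
The set $\I$ of values of type (i) is open and nonempty, and the energy share $\xi(x)$ is injective on $\I$.
\end{lemma}

\subsection{For theorem \ref{angle}}

\begin{lemma}\label{bend}
Let $Z<9/4$. For almost every $y_0\in\partial D$ and every $x\in\I$, the final angle $\theta$ of the orbit in lemma \ref{key}(A) is such that $\e_0^{-1/4}(\pi-\theta)$ stays between two positive constants as $\e_0\to0$.
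\end{lemma}

The lemmas are proved in section \ref{sec:lemmas} and the theorems in section \ref{sec:theorems}.

\section{Bound electrons, flux, and cross sections.}

\subsection{Tight states}
From now on $E\ge0$. The Lagrange--Jacobi identity
\begin{equation}\label{LJ}
\tfrac12\tfrac{d^2}{dt^2}r^2=\tfrac12|p|^2+E
\end{equation}
shows that $r^2$ is strictly convex. We call a state \emph{outgoing} if $\dot r\ge0$.

Collisions of one electron with the nucleus are regularized in the usual way \cite{SS}. This enlarges phase space to an analytic manifold, on which the vector field multiplied by $r_1r_2$ is analytic and has no new zeros. If $q_1,p_1,q_2$ and the Kepler energy of the second electron are bounded, and $r_1,r_{12}$ are bounded below, then the state lies in a compact set. Triple collision is not regularized.

Suppose $r_2\le r_1$, the other case being symmetric, and define
\begin{equation}\label{b}
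b=\tfrac12|p_1|^2-\frac{Z-1}{r_1}-E=\frac Z{r_2}-\tfrac12|p_2|^2-\frac1{r_{12}}+\frac1{r_1}.
\end{equation}
When the first electron is far away, $b$ is nearly the binding energy of the second. Call the state \emph{tight} if $br\ge C_0$, where $C_0$ is a large constant. Tight states have $r_2\le r_1/4$, so their labeling is unambiguous.

\begin{prop}\label{tight}
If $C_0$ is large enough, a solution which starts at a tight outgoing state with $b=b_0$ exists for all future time. Along it $r_2$ is bounded, $r_1\to\infty$, and $b$ stays in $[b_0/2,2b_0]$ and converges. The limit of $b$ is a $C^1$ function on the open set of states which become tight and outgoing, and it has no critical points on any energy level.
\end{prop}

\begin{proof}
Scale so that $r=1$ at $t=0$, and hence $b_0\ge C_0$. As long as $b_0/2\le b\le2b_0$, equation \eqref{b} gives $r_2\le4Z/b_0$ and shows that $|p_1|^2$ is comparable to $b_0+E$. By \eqref{LJ}, $r^2\ge1+C^{-1}(b_0+E)t^2$. Also
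\begin{equation}\label{bdot}
\dot b=p_1\cdot\Big(\frac{q_1-q_2}{r_{12}^3}-\frac{q_1}{r_1^3}\Big)=O\big(|p_1|\,r_2\,r^{-3}\big).
\end{equation}
So the total variation of $b$ is at most $C/b_0$, and the assumed bounds persist. Since $br\to\infty$, the set in the last sentence is open. Differentiability and the absence of critical points are proved in the appendix.
\end{proof}

By looking at the first tight moment we obtain a useful consequence:
\begin{equation}\label{ebound}
\text{if an outgoing state is not tight, then the limit of $b$ is at most }2C_0/r,
\end{equation}
provided the solution does become tight later.

\subsection{Flux and cross section}\label{sec:flux}
Let $\Orb$ be the manifold of orbits which are tight in the remote past. Its charts are local cross sections to the flow, which can be taken away from collisions. Let $e$ be the limit of $b$ as $t\to-\infty$. This is the binding energy of the target. The orbits of energy $E$ form a symplectic manifold $\Orb_E$ of dimension ten, and its volume $\mu_E$ is the flux measure. By proposition \ref{tight}, applied in reversed time, the measure
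\[\nu_E=\delta(e-1)\,\mu_E\]
is well defined on the $C^1$ hypersurface $e=1$.

On a distant cross section $r_1=R$, the measure $\mu_E$ is the product of the Liouville measure of the target and the symplectic volume of $T^*S^2$. In terms of the incoming direction $\Omega$ and the impact parameter $\beta$, the second factor becomes $2(e+E)\,d\Omega\,d^2\beta$ as $R\to\infty$. Thus $\nu_E$ describes a uniform isotropic beam falling on a microcanonical target. Allowing for the two choices of projectile, we arrive at the usual classical cross section.

\begin{definition}\label{def:sigma}
Let $g$ be the Liouville measure of the Kepler energy surface $\frac12|p|^2-Z/|q|=-1$. The ionization cross section is
\[\sigma(E)=\frac{\nu_E\{\text{ionizing orbits}\}}{16\pi g\,(1+E)}.\]
\end{definition}

At its minimum size $r_{\min}$, an orbit is outgoing in both time directions. If it is ionizing, it is not tight there. So \eqref{ebound}, in reversed time, gives
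\begin{equation}\label{rmin}
r_{\min}\le2C_0\qquad\text{for ionizing orbits with }e=1 .
\end{equation}
Let $\X$ be the set of orbits with $e=1$ and $0\le E\le1$ which reach the size $r=4C_0$. On first reaching it they are tight, by \eqref{ebound}, and so have $1/2\le b\le2$. Therefore $\X$ is compact. Let $J=q_1\times p_1+q_2\times p_2$ be the angular momentum.

\begin{prop}\label{smallJ}
For small $E$ and $\delta$ we have $\nu_E\{\gamma\in\X:|J|\le\delta\}\le C\delta^2$.
\end{prop}

\begin{proof}
Take an orbit in $\X$ with $E=0$ and $J=0$. At a distant point of it, vary $p_1$ perpendicularly to itself. This preserves the energy. Since $q_1\cdot p_1\ne0$, the resulting variations $q_1\times\delta p_1$ of $J$ span a plane. The scaling $(q,p)\mapsto(kq,k^{-1/2}p)$ preserves $E=0$ and $J=0$ and changes $e$ to $e/k$. Hence $e$ and two suitable components of $J$ have independent differentials on $\Orb_0$ at this orbit. They are part of a $C^1$ coordinate system on $\Orb_E$ nearby, for all small $E$, and in these coordinates the estimate is clear. By compactness, finitely many such charts cover the set in question.
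\end{proof}

\section{Set-up}

\subsection{McGehee coordinates}
Put $s=q/r$, $z=r^{1/2}p$, $v=s\cdot z$ and $\e=Er$. With the time change $dt=r^{3/2}d\tau$, Newton's equations become
\[s'=z-vs,\qquad z'=\nabla U(s)+\tfrac12vz,\qquad (\log r)'=v,\]
and we have
\begin{equation}\label{lyap}
\e=\tfrac12|z|^2-U(s),\qquad \e'=v\e,\qquad v'=\tfrac12|z-vs|^2+\e .
\end{equation}
The regularized states $(s,z)$ with $\e\ge0$ form the eleven-dimensional manifold $\M$. We multiply the vector field by a further positive factor, invariant under rotations, so that it extends smoothly over the binary collisions and satisfies $(\log r)'=\pm1$ near the restpoints. The new time is still called $\tau$. By \eqref{lyap}, $v$ increases strictly along every orbit of $\M$ which is not a restpoint.

The set
\[\K=\{br\le C_0,\ \e\le1\}\subset\M\]
is compact. To see this take $r=1$ and $r_2\le r_1$. The first expression in \eqref{b} bounds $|p_1|$, and bounds $b$ from below. The second then gives $1/r_{12}\le Z/r_2+C$. Since $r_{12}$ is of order one when $r_2$ is small, $1/r_{12}$ is bounded. So the Kepler energy of the second electron is bounded too.

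\subsection{Restpoints}
At a restpoint $\e=0$, $z=vs$ and $v^2=2U(s)$, and $s$ is a central configuration. We check in the appendix that the only central configurations are those of \eqref{wan}. So the restpoints form two spheres: $N$, on which $v=v_0>0$, and its time reversal, on which $v=-v_0$. We label the points of $N$ by the unit vector $n$.

\begin{prop}\label{evals}
The eigenvalues at a point of $N$ are
\[\la,\qquad 1,\qquad -\la-\tfrac12,\]
each taken once, and
\[0,\qquad -\tfrac12,\qquad \tfrac14\big(-1\pm\sqrt{1-8\nu}\big),\]
each taken twice, where $\nu=1/(4Z-1)$. The first three belong to the collinear problem on the line of $n$, with $1$ corresponding to $\e$. The zeros are tangent to $N$. The last four belong to the bending variations $\delta q_1=\delta q_2\perp n$, and have negative real part.
\end{prop}

The computation is in the appendix.

\subsection{Stable and unstable manifolds}\label{sec:box}
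The sphere $N$ is a normally hyperbolic manifold of restpoints \cite{HPS}. Its stable manifold is a smooth hypersurface in $\{\e=0\}$, fibered by the analytic stable manifolds of the individual restpoints. Each $W^u(n)$ is two-dimensional and lies in the collinear problem, since that invariant subsystem contains both unstable directions.

Choose coordinates $(y,w,\e)$ near $N$, compatible with rotations, so that the local stable manifold is $\{w=\e=0\}$ and the linearization along $N$ is block diagonal. Then
\begin{equation}\label{local}
\e'=\e,\qquad w'=aw+a_1\e,
\end{equation}
where $a,a_1$ are smooth and $a=\la$ on $N$. Let $D$ be the disk bundle of radius $\delta_1$ over $N$ in the stable manifold, in an adapted metric. Take $1\gg\delta_1\gg\delta_2\gg\delta_3$, and let $\Bx$ be the corresponding box. Orbits cross the face $y\in\partial D$ inward and the faces $|w|=\delta_2$ outward. In $\Bx$ we may assume that $a\ge\la-\eta$, that all variations grow at most like $e^{(\la+\eta)\tau}$, and that variations with $\delta\e=0$ satisfy
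\begin{equation}\label{cone}
|\delta y|'\le\eta\max(|\delta y|,|\delta w|),\qquad |\delta w'-\la\,\delta w|\le\eta\max(|\delta y|,|\delta w|).
\end{equation}
In particular the cone $|\delta y|\le|\delta w|$ is forward invariant.

\subsection{Ionizing motions pass near the restpoints at infinity}

\begin{prop}\label{localize}
For every neighborhood $\mathcal V$ of $N$ there are $L,\e_*>0$ such that any orbit segment of duration $2L$ in $\K\cap\{v\ge0,\ \e\le\e_*\}$ has its midpoint in $\mathcal V$.
\end{prop}

\begin{proof}
Otherwise compactness gives a complete orbit in $\K\cap\{v\ge0,\ \e=0\}$ which is not a restpoint. Since $v$ is a strict Lyapunov function, both of its limit sets lie in $N$. But then $v\equiv v_0$, a contradiction.
\end{proof}

Apply this with $\mathcal V$ defined by $y\in\operatorname{int}D$, $|w|<\delta_2$ and $\e$ small. In $\K$, the quantities $r$ and $\e$ change by at most a factor $e^{CL}$ in time $L$. We shrink $\delta_3$ so that $\delta_3e^{CL}\le\e_*$.

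\begin{cor}\label{enters}
There is $C_1$ such that, for small $E>0$, every ionizing orbit with $e=1$ crosses the entry face at a size $r_0\le C_1$, and then stays in $\Bx$ until $\e=\delta_3$.
\end{cor}

\begin{proof}
After its minimum size the orbit is never tight, so it stays in $\K$ while $\e\le1$. By \eqref{rmin} it begins this phase with $\e\le2C_0E$, and it is then outside $\Bx$ because $v=0$. By proposition \ref{localize} it is in $\Bx$ from time $L$ after the minimum until $\e=\delta_3$.
\end{proof}

\section{Proofs of lemmas \ref{key}, \ref{eject} and \ref{bend}}\label{sec:lemmas}

\subsection{Proof of part (A) of lemma \ref{key}}
Put $T=\log(\delta_3/\e_0)$. The segment $y=y_0$, $\e=\e_0$ is tangent to the invariant cone. Before time $T$, its orbits can leave $\Bx$ only through the faces $|w|=\delta_2$, and they do so transversally. Hence the surviving part of the segment is an interval, which $w(T)$ maps diffeomorphically and increasingly onto $[-\delta_2,\delta_2]$. This defines $W$.

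By \eqref{local}, $(w/\e)'=(a-1)(w/\e)+a_1$. Since $a>1$, integrating backward from the exit gives $|w|\le C\e$. As $y$ is attracted to $N$, we obtain, for some $\kappa>0$,
\begin{equation}\label{close}
|w|\le C\e,\qquad \dist\big((y,w,\e),N\big)\le C\big(e^{-\kappa\tau}+e^{\tau-T}\big)\qquad(0\le\tau\le T).
\end{equation}
Consequently every variation with $\delta\e=0$ satisfies
\begin{equation}\label{dw}
\delta w'=\big(a+O(\e)\big)\,\delta w+O(\e)\,|\delta y| .
\end{equation}

First vary $\log\e_0$ with $y_0$ and $x$ fixed, and compare the orbits at equal values of $\e$. The variation has $\delta y(0)=O(1)$ and $\delta w(T)=0$. It therefore satisfies $|\delta w|\le|\delta y|$ throughout, and \eqref{cone} gives $|\delta y|\le Ce^{\eta\tau}$. The coefficient of $\delta w$ in \eqref{dw} is at least $\la-\eta$. Integrating backward,
\[|\delta w(0)|\le C\int_0^Te^{-(\la-\eta)\tau}\,\e_0e^{\tau}\,e^{\eta\tau}\,d\tau\le C\e_0 .\]
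Since $\e_0\partial_{\e_0}W=\delta w(0)+w'(0)$, the first estimate follows.

Next vary $w_0$ alone. This variation stays in the cone, and
\[-\log\partial_xW=\la T+\int_0^Th\,d\tau,\qquad h=\frac{\delta w'}{\delta w}-\la .\]
By \eqref{close} and \eqref{dw}, $|h|\le C(e^{-\kappa\tau}+e^{\tau-T})$. This gives the second estimate.

Now let $T\to\infty$. For fixed $\tau$, the orbit converges to the orbit of $y_0$ in $D$, and $h$ converges to the value of $a-\la$ there. By \eqref{close} the speed of the orbit is integrable, uniformly in $T$, so its midpoint tends to $n(y_0)$. Hence, for fixed $T-\tau$, it converges to the orbit of $W^u(n(y_0))$ through $(x,\delta_3)$. The direction of the variation converges to the tangent of $W^u(n(y_0))\cap\{\e=\text{const}\}$, because directions in the cone approach one another exponentially. By dominated convergence, $\int_0^Th\,d\tau$ tends to the sum of a continuous function of $y_0$ and a continuous function of $x$. The latter does not depend on $n(y_0)$, by rotational symmetry. \qed

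\subsection{Proof of part (B) of lemma \ref{key}}
The orbit of $y_0\in\partial D$ tends to $N$, so it has no tight outgoing state. Followed backward, it stays in $\K$ as long as $v\ge0$. It must reach $v<0$, since otherwise it would be homoclinic to $N$. By compactness of $\partial D$, every nearby entry point $P$ reaches $v<0$ within a bounded backward time, inside a fixed compact subset of $\M$.

Give $P$ the size $r=1$ and reverse time, so that the orbit is now outgoing from this compact set. Proposition \ref{tight} and \eqref{ebound} show that $\he\le C$. Suppose $\he(P)>0$, and follow the reversed orbit onward until it is tight, stopping at once if it is tight already. Let $r_*$ be its size then. The final state lies in a fixed compact set of tight outgoing states, and $r_*$ is comparable to $1/\he$. Up to this moment $\e\le C\e_0/\he$, which is less than $\delta_3$ if $c_0$ is small.

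By proposition \ref{localize} the reversed orbit is in $\Bx$ except during a bounded total time. In $\Bx$ the time is $\log r$, so the whole duration is at most $\log r_*+C$. A unit variation of $P$ therefore produces variations of the final state, and of $\log r_*$, of size at most $Cr_*^{\la+\eta}$. Here we keep the duration fixed. Now $\he=\Theta/r_*$, where $\Theta$ is the product of $r$ and the limit of $b$, evaluated at the final state. By proposition \ref{tight}, $\Theta$ is a positive $C^1$ function on the compact set. The derivative estimate follows.

If $\he$ is bounded away from zero along a convergent sequence, then the durations are bounded. So the reversed orbit of the limit point also reaches a tight outgoing state. \qed

\subsection{Proof of part (C) of lemma \ref{key}}
Consider the collinear problem at zero energy, with the electrons on opposite sides of the nucleus. Put $(r_1,r_2)=r(\cos\varphi,\sin\varphi)$. The restpoint with $v=-v_0$ has two unstable branches, which are interchanged by swapping the electrons. Their time reversals lie in the stable manifold of $N$ and cross $\partial D$. So it suffices to show that a branch becomes tight while outgoing. If it did not, it would stay in $\K$ and converge to $N$. Suppose that it does.

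Put $V=v/v_0$ and $u=U(\varphi)/U(\pi/4)$. Let $u_\infty$ be the corresponding quotient for the potential $1/r_1+1/r_2$. Then
\[u_\infty=\frac{\cos\varphi+\sin\varphi}{\sqrt2\,\sin2\varphi},\qquad
u=u_\infty\,\frac{4Z-4r_1r_2/(r_1+r_2)^2}{4Z-1},\]
and so
\[1\le u_\infty\le u\le\frac4{3\sin2\varphi}.\]
Along the connection $|V|<1$. Hence $\varphi$ moves monotonically, except for bouncing at $0$ and $\pi/2$. Let $\ell$ be the total angle traveled from the initial value $\pi/4$. By \eqref{lyap},
\begin{equation}\label{V}
\frac{dV}{d\ell}=\tfrac12\sqrt{u-V^2},\qquad V(0)=-1 .
\end{equation}
The connection ends with $V=1$ at $\ell=m\pi/2$, for some integer $m\ge1$. Its time reversal is again one of the two branches, so $V(m\pi/4)=0$.

The increase of $V$ over $0\le\ell\le\pi/2$ is at most
\[\frac1{\sqrt3}\int_0^{\pi/2}\frac{d\varphi}{\sqrt{\sin2\varphi}}\le\frac\pi{\sqrt3}<2 .\]
Thus $m\ge2$, and hence $V(\pi/2)\le0$.

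Without the repulsion there is an explicit connection, in which $r_1$ and $r_2$ are proportional to $|t-1|^{2/3}$ and $|t+1|^{2/3}$. It gives a solution $V_\infty$ of \eqref{V}, with $u_\infty$ in place of $u$, and $V_\infty(\pi/2)=0$ by symmetry. The unstable eigenvalue at the initial restpoint is $\la+\frac12$, so
\[V=-1+\tfrac14\big(\la+\tfrac12\big)\ell^2+o(\ell^2).\]
The same formula holds for $V_\infty$ with $\la=1$. Therefore $V>V_\infty$ for small $\ell$. On compact subintervals of $(0,\pi/2]$, equation \eqref{V} and the inequality $u\ge u_\infty$ give $(V-V_\infty)'\ge-C|V-V_\infty|$. So $V(\pi/2)>0$, a contradiction. \qed

\subsection{Proof of lemma \ref{eject}}
Scale to $E=1$. The solutions in question are collinear. They are ejected from triple collision at $t=0$, with $\dot r_1,\dot r_2>0$ at first, and they satisfy
\[\ddot r_i=-\frac Z{r_i^2}+\frac1{(r_1+r_2)^2}.\]

Suppose that one velocity, say $\dot r_2$, is the first to vanish. Put
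\[h_2=\tfrac12\dot r_2^2-\frac Z{r_2}+\frac1{r_1+r_2},\quad\text{so that}\quad
\dot h_2=-\frac{\dot r_1}{(r_1+r_2)^2},\quad \tfrac12\dot r_1^2-\frac Z{r_1}=1-h_2 .\]
At that moment $h_2<0$. These identities show that $\dot r_1$ stays greater than $\sqrt2$ from then on, and that $h_2$ keeps decreasing. So $r_2$ is bounded, $r_1\to\infty$, and $b=-h_2+1/r_1$ is bounded below by a positive number. The solution becomes tight while outgoing, and proposition \ref{tight} gives (ii).

Otherwise both $r_i$ are increasing and concave. They tend to infinity, with limiting speeds $|u_1|,|u_2|$ whose squares sum to $2$. The potential is convex on the quadrant $r_1,r_2>0$, because
\[\frac{(\delta r_1+\delta r_2)^2}{(r_1+r_2)^3}\le\frac{\delta r_1^2}{r_1^3}+\frac{\delta r_2^2}{r_2^3}\]
by the Cauchy--Schwarz inequality. The difference $\Delta(t)$ of two distinct solutions of this kind therefore satisfies $\Delta\cdot\ddot\Delta\ge0$. So $|\Delta|$ is convex. It vanishes at $t=0$, but not identically, and hence grows at least linearly. Thus distinct solutions have distinct limiting speeds. In particular, at most two of them have a limiting speed equal to zero.

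If both speeds are positive, all three distances grow linearly. For nearby spatial solutions the velocities then change by $O(1/t_1)$ after any large time $t_1$. This gives (i). Finally, the symmetric solution $r_1=r_2$ is of type (i). Its orbit in $\M$ is tangent to the $\e$-axis, so it leaves $\Bx$ through the face $\e=\delta_3$. \qed

\subsection{Proof of lemma \ref{bend}}
The states whose positions and velocities all lie on one line through the nucleus form an invariant submanifold of $\M$ containing $N$. By proposition \ref{evals}, when $Z<9/4$ the linearization normal to it is diagonalizable, with eigenvalues of real part at most $-1/4$. Hence a suitably measured distance $d$ from this submanifold satisfies
\[d'\le\big(-\tfrac14+C\dist(\,\cdot\,,N)\big)\,d .\]
By \eqref{close}, $d\le C\e_0^{1/4}$ at the exit.

Fix $x\in\I$, scale to $E=1$, and let $t=0$ at the exit. For small $\e_0$ all three distances are at least $(1+t)/C$. Each Cartesian component of $(q_1,q_2)$, regarded as a vector $\zeta\in\R^2$, solves one and the same linear equation
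\[\ddot\zeta=S(t)\zeta,\qquad S\text{ symmetric},\quad |S(t)|\le C(1+t)^{-3}.\]
The linear map from initial data to final velocity is bounded. It has a bounded right inverse, as one sees by starting with $\zeta=0$ at a large time. A solution in its kernel has $\zeta$ bounded and $\dot\zeta\to0$, so the Wronskian of two such solutions vanishes.

The components perpendicular to the nearby line have initial data $O(\e_0^{1/4})$. This gives the upper bound $\pi-\theta\le C\e_0^{1/4}$.

For the lower bound take the two components perpendicular to $\hat u=u_1/|u_1|$. Their initial data are again $O(\e_0^{1/4})$, their final velocities are $O(\pi-\theta)$, and their Wronskian is $\pm J\cdot\hat u$. Each differs from an element of the kernel by a solution with initial data $O(\pi-\theta)$. Therefore
\[|J\cdot\hat u|\le C\e_0^{1/4}(\pi-\theta).\]
In the present units the entry point has size $\e_0$. So $J\cdot\hat u=\e_0^{1/2}(j(y_0)+o(1))$, where $j(y)=J\cdot n(y)$ is evaluated at size one.

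It remains to see that $j\ne0$ almost everywhere on $\partial D$. On the stable manifold of a single restpoint $j$ is analytic. It is not identically zero, because its quadratic part is nonzero on the bending variations. So its zero set is null in $D$. This set is invariant under the flow, and hence it is null in $\partial D$ as well. \qed

\section{Symplectic structure and proofs of theorems \ref{main}, \ref{sharing} and \ref{angle}}\label{sec:theorems}

The scaling $(q,p)\mapsto(kq,k^{-1/2}p)$ multiplies the symplectic form by $k^{1/2}$ and the energy by $k^{-1}$. At energy $E$, the entry face gives a ten-dimensional cross section, with coordinates $y_0$, $w_0$ and the size $r_0$. Here $\e_0=Er_0$. The flux measure is the fifth power of the symplectic form, up to a constant, so
\[d\mu_E=r_0^{5/2}\,m(y_0,w_0,Er_0)\,dy_0\,dw_0\,\frac{dr_0}{r_0},\]
where $m$ is smooth and positive up to $\e_0=0$.

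\begin{proof}[Proof of theorems \ref{main} and \ref{sharing}]
Enlarge $C_1$ so that it exceeds the bound on $\he$ in lemma \ref{key}(B). By corollary \ref{enters} and lemma \ref{key}(A), each ionizing orbit with $e=1$ is described by a triple $(y_0,x,r_0)$ with $r_0\le C_1$. The triple is unique, since $\e$ is monotone in $\Bx$. In these coordinates
\begin{equation}\label{flux}
d\mu_E=r_0^{5/2}\,m\,\partial_xW\,dy_0\,dx\,\frac{dr_0}{r_0},\qquad e=\frac{\he(P)}{r_0},
\end{equation}
where $P=\big(y_0,\,W(y_0,x,Er_0),\,Er_0\big)$.

We first discard the closest approaches to triple collision. On the entry face $|J|\le Cr_0^{1/2}$. So the orbits with $r_0<E^2$ have $|J|\le CE$. By proposition \ref{smallJ}, the ionizing ones among them have $\nu_E$-measure $O(E^2)$, which is $o(E^\la)$.

Now fix $(y_0,x)$ and let $r_0$ vary in $[E^2,C_1]$. At any point where $e\ge1$ we have $\he\ge r_0$, and so $\e_0\le E\he$. Parts (A) and (B) of lemma \ref{key} give
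\[\Big|\frac{\partial\log\he}{\partial\log r_0}\Big|\le CEr_0\cdot r_0^{-\la-\eta}\le CE^{3-2(\la+\eta)} .\]
The right side tends to zero. Thus
\begin{equation}\label{mono}
\frac{\partial\log e}{\partial\log r_0}=-1+o(1)\qquad\text{uniformly where }e\ge1 .
\end{equation}
By the last statement of lemma \ref{key}(B), the set of $r_0$ where $e\ge1$ is closed. If $e=1$ at some point, then \eqref{mono} shows that $e>1$ at all smaller values of $r_0$ in the interval. So the equation $e=1$ has at most one root, which we call $r_E(y_0,x)$.

Write $\he_0(y_0)=\he(y_0,0,0)$. As $E\to0$, the point $P$ tends to $(y_0,0,0)$, uniformly in $r_0$. If $\he_0(y_0)>0$, then $\he$ is continuous there, so the root exists for small $E$ and $r_E\to\he_0(y_0)$. If $\he_0(y_0)=0$, the last statement of lemma \ref{key}(B) shows that any roots tend to zero.

Integrate over $r_0$ in \eqref{flux}, using \eqref{mono}. We obtain
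\begin{equation}\label{integral}
E^{-\la}\!\int_{\rm ionizing}\!F\,d\nu_E
=\iint \mathbf 1_{\rm ion}\,F\;r_E^{5/2+\la}\,m\,\frac{\partial_xW}{\e_0^{\la}}\,\big(1+o(1)\big)\,dy_0\,dx+o(1),
\end{equation}
where the integrand is evaluated at the root, and is zero if there is none. The integrand is uniformly bounded, by lemma \ref{key}(A).

Let $x$ be different from the two exceptional values of lemma \ref{eject}. Since the exit point converges, $\mathbf 1_{\rm ion}\to\mathbf 1_\I(x)$, and for $x\in\I$ we have $\xi\to\xi(x)$ and $\theta\to\pi$. If $\he_0(y_0)>0$, the orbit itself converges in $\X$ to the zero energy orbit $\gamma(y_0)$ through $y_0$, scaled so that $e=1$. By dominated convergence, \eqref{integral} tends to
\begin{equation}\label{limit}
\int_{\{\he_0>0\}}\int_\I F\big(\gamma(y_0),\xi(x),\pi\big)\;\he_0(y_0)^{5/2+\la}\,m(y_0,0,0)\,A(y_0)\,B(x)\,dx\,dy_0 .
\end{equation}

The measure in \eqref{limit} is a product, and it is finite. It is nonzero, because $\I$ and $\{\he_0>0\}$ are open and nonempty, by lemma \ref{eject} and lemma \ref{key}(C). Let $\rho$ be the normalized image of $B\,dx$ under $\xi$. It has no atoms, since $\xi$ is injective. Let $\nu_*$ be the image under $\gamma$ of the other factor, multiplied by $\int_\I B\,dx$. This proves theorem \ref{sharing}. Taking $F=1$ gives theorem \ref{main}, with $c=\nu_*(\X)/16\pi g$.
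\end{proof}

\begin{proof}[Proof of theorem \ref{angle}]
For almost every $(y_0,x)$ in the domain of \eqref{limit}, we have $\e_0/E\to\he_0(y_0)>0$. By lemma \ref{bend}, the ratio $(\pi-\theta)/E^{1/4}$ then has positive lower limit and finite upper limit. Choose $C$ so that both limits lie in $(C^{-1},C)$, except on a set carrying less than the fraction $\delta$ of the measure in \eqref{limit}. Apply Fatou's lemma to \eqref{integral}, with $F$ replaced by the indicator of the stated inequalities, and divide by the limit for $F=1$.
\end{proof}

\section{Appendix}
Here are the calculations postponed above.

\begin{proof}[Proof of proposition \ref{evals}]
At a central configuration the acceleration of each electron is $-k$ times its position, with the same $k$ for both. This forces $q_1$ and $q_2$ to be parallel. If they point the same way and $r_2<r_1$, then $Z/r_2^3<k<Z/r_1^3$, which is impossible. If they point in opposite directions, subtracting the two expressions for $k$ gives
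\[\Big(\frac1{r_1}-\frac1{r_2}\Big)\Big[Z\Big(\frac1{r_1^2}+\frac1{r_1r_2}+\frac1{r_2^2}\Big)-\frac1{(r_1+r_2)^2}\Big]=0 .\]
The bracket is positive, so $r_1=r_2$.

Linearize along \eqref{wan}. The variations with $\delta q_1=-\delta q_2$ belong to a Kepler problem. They contribute $0$ twice from rotations, $-1/2$ twice from the scaled angular momentum $J/r^{1/2}$, and $1$ from $\e$. The variations with $\delta q_1=\delta q_2=\zeta$ satisfy
\[\ddot\zeta=\frac{2(1+\nu)}{9t^2}\big(3(\zeta\cdot n)n-\zeta\big),\qquad 1+\nu=\frac{4Z}{4Z-1}.\]
An eigenvalue $\gamma$ corresponds to a solution proportional to $r^{1+\gamma}$, that is, to $t^{2(1+\gamma)/3}$. Hence
\[(1+\gamma)(2\gamma-1)=2(1+\nu)\quad\text{for }\zeta\parallel n,\qquad (1+\gamma)(2\gamma-1)=-(1+\nu)\quad\text{for }\zeta\perp n .\]
The roots are the numbers \eqref{eigs}.
\end{proof}

\begin{proof}[End of the proof of proposition \ref{tight}]
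Fix a solution along which $b\to b_\infty$, and start it at a time when $r_1=R$ is large. Use the Kustaanheimo--Stiefel coordinate $u\in\R^4$ of the inner electron, so that $|u|^2=r_2$, and the time $\varsigma$ defined by $dt=r_2\,d\varsigma$. By \eqref{b}, \eqref{bdot} and \cite{SS}, the equations take the form
\[u''+\tfrac12bu=G_1,\qquad q_1'=|u|^2p_1,\qquad p_1'=G_2,\qquad b'=p_1\cdot G_3 .\]
The $G_i$ are smooth functions of $(u,q_1)$, with $G_1,G_2=O(r_1^{-2})$ and $G_3=O(r_1^{-3})$. A derivative in $u$ preserves these orders, and a derivative in $q_1$ gains one power of $1/r_1$.

The variables $u,u',p_1$ are bounded. Since $u$ is nearly a harmonic oscillator of nonzero amplitude, $r_1$ is comparable to $\varrho=R+\varsigma$. Hence $b-b_\infty=O(\varrho^{-2})$. Put $\|\delta u\|^2=|\delta u'|^2+\frac12b_\infty|\delta u|^2$. The variational equations give
\begin{align*}
|\delta b|'&\le C\big(\varrho^{-3}\|\delta u\|+\varrho^{-3}|\delta p_1|+\varrho^{-4}|\delta q_1|\big),\\
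\|\delta u\|'&\le C\big(|\delta b|+\varrho^{-2}\|\delta u\|+\varrho^{-3}|\delta q_1|\big),\\
|\delta p_1|'&\le C\big(\varrho^{-2}\|\delta u\|+\varrho^{-3}|\delta q_1|\big),\\
|\delta q_1|'&\le C\big(\|\delta u\|+|\delta p_1|\big).
\end{align*}
Let $Q(\varsigma)$ be the supremum over $[0,\varsigma]$ of the largest of $|\delta b|$, $\|\delta u\|/\varrho$, $|\delta p_1|/\varrho$ and $|\delta q_1|/\varrho^2$. Integrating the four inequalities in the order listed gives
\[Q(\varsigma)\le CQ(0)+C\int_0^\varsigma\varrho^{-2}Q .\]
By Gronwall's inequality $Q\le CQ(0)$, and so $|\delta b'|\le CQ(0)\varrho^{-2}$. These bounds are uniform for nearby solutions and for large $R$. Thus $b$ converges together with its first derivatives, $b_\infty$ is $C^1$, and
\[|\delta b_\infty-\delta b(0)|\le CQ(0)/R .\]

Finally, choose the starting time so that $r_2$ and $|p_2|$ are of order one, and take $\delta q=0$, $\delta p_1=p_1/|p_1|^2$ and $\delta p_2=-p_2/|p_2|^2$. Then $\delta E=0$, $\delta b(0)=1$ and $Q(0)\le C$. For large $R$ we conclude that $\delta b_\infty\ne0$.
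\end{proof}

\end{document}
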